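\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ppp}{\partial}
\newcommand{\www}{\widetilde}
\newcommand{\OOO}{\Omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\mathrm{Re}\,}
\allowdisplaybreaks

\title{\bf Three-dimensional coefficient inverse problems with one source
or backscattering data in a layered half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the heat and wave equations
$\rho(x)\ppp_t^\alpha u=\Delta u-q(x)u$, $\alpha=1,2$, in a
three-dimensional half-space made of a flat layer and a substrate.
One of the coefficients $\rho$, $q$ is unknown in an arbitrary compact
subset of the layer, where it is only bounded and measurable.
We prove global uniqueness for three formally determined problems.
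First, with zero initial value, one boundary source and the trace of the
solution on any open part of the boundary determine the coefficient.
Second, so do backscattering data, for which source and receiver coincide.
Third, under a condition on the depth of the unknown region, one trace
determines both $\rho$ and an unknown nonnegative, nonzero initial value.
No smallness, smoothness, convexity or genericity is assumed.
The contrast between the layer and the substrate may be arbitrarily small,
but it must not be zero.
\end{abstract}

\section{Introduction and main results.}

Let $\OOO=\{x=(x',x_3)\in\R^3;\,x_3>0\}$. We fix $\ell>0$ and
$\gamma>0$ with
$$
\gamma\ne1,
$$
and set $\rho_0(x)=1$ for $0<x_3<\ell$ and $\rho_0(x)=\gamma^2$ for
$x_3>\ell$. This layer over a substrate is a standard reference medium
in seismology and ocean acoustics (Pekeris \cite{Pe}). Let
$$
K=\{x;\ |x'|\le r_0,\ d_0\le x_3\le d_1\},\qquad r_0>0,\quad 0<d_0<d_1<\ell .
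$$
Every compact subset of the open layer lies in such a cylinder.
A pair of real functions $\rho,q\in L^\infty(\OOO)$ is called
{\it admissible} if $\inf\rho>0$ and $(\rho,q)=(\rho_0,0)$ outside $K$.
We study
\begin{equation}\label{eq}
\rho(x)\ppp_t^\alpha u=\Delta u-q(x)u,\qquad x\in\OOO,\ 0<t<T,
\end{equation}
in two situations, and all the theorems hold in both.
\\
{\bf (i) the heat equation:} $\alpha=1$, and $T>0$ is arbitrarily small.
\\
{\bf (ii) the wave equation with sound speed $\rho^{-1/2}$:}
$\alpha=2$ and $T=\infty$.

Let $\mu\in C_0^\infty(0,T)$, $\mu\not\equiv0$, and let $g$ be a finite
real measure on $\ppp\OOO$ with compact support. We impose
\begin{equation}\label{input}
-\ppp_{x_3}u=\mu(t)g\quad\mbox{on }\ppp\OOO,\qquad u=0\quad\mbox{for }t\le0 .
\end{equation}
The Dirac measure $g=\delta_y$ is a point source at $y\in\ppp\OOO$.
Solutions are defined by the Laplace transform in $t$. The difference of
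two solutions with the same input is continuous up to $\ppp\OOO$
(see Section 2). Throughout, a tilde marks the objects belonging to a second
admissible pair $(\www\rho,\www q)$, and $\Gamma$ is an arbitrary nonempty
open subset of $\ppp\OOO$.
\\
{\bf Inverse coefficient problem with one source.}
{\it Determine $\rho$ or $q$ from $u|_{(0,T)\times\Gamma}$ for one fixed
input (\ref{input}).}

\begin{theorem}\label{T1}
Let $u,\www u$ solve (\ref{eq})--(\ref{input}) for two admissible pairs,
and let
$$
u=\www u\quad\mbox{on }(0,T)\times\Gamma .
$$
{\bf Case 1: the leading coefficient.}
If $q=\www q=0$ and $g(\ppp\OOO)\ne0$, then $\rho=\www\rho$.
\\
{\bf Case 2: the potential.}
If $\rho=\www\rho=\rho_0$ and $g=\delta_y$ for some $y\in\ppp\OOO$,
then $q=\www q$.
\end{theorem}

In one dimension, uniqueness with zero initial value and one input goes back
to Pierce \cite{Pi}. Imanuvilov and Yamamoto \cite[Theorem 4]{IY1} obtained it
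on half of the interval with no condition at the far end, and their article
is the starting point of the present one. Their tool, the transformation
operator, is one-dimensional. Unlike them, we have to know the medium outside
the region of interest.

In higher dimensions, the method of Bukhgeim and Klibanov \cite{BK} needs a
solution which, at some moment, vanishes nowhere in the unknown region.
The case of a medium at rest and a single source is a long-standing open
problem; see Klibanov, Li, Niu and Romanov \cite{KLNR} for a recent
discussion. Known results concern, for example, coefficients which are analytic
in the horizontal variables (Romanov \cite{Ro}), generic potentials
(Stefanov \cite{St2}), or potentials probed by two waves
(Rakesh and Salo \cite{RS}). One measurement also suffices if the input
is designed to encode infinitely many experiments
(Helin, Lassas and Oksanen \cite{HLO}, Kian, Li, Liu and Yamamoto \cite{KLLY}).
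To our knowledge, Theorem \ref{T1} is the first global uniqueness theorem
in three dimensions for a general sound speed or potential and one
ordinary source.

Next let $u_y$ denote the solution with $g=\delta_y$.
\\
{\bf Inverse backscattering problem.}
{\it Determine $\rho$ or $q$ from $u_y(t,y)$, $0<t<T$, for $y$ in a
subset of $\ppp\OOO$.}

Here the singular part of $u_y$ at $y$, which is independent of the unknown
coefficient, is subtracted.

\begin{theorem}\label{T2}
Let two admissible pairs satisfy either $q=\www q=0$ or
$\rho=\www\rho=\rho_0$. Set $f=\rho-\www\rho$ in the first case
and $f=q-\www q$ in the second. If
\begin{equation}\label{back}
(u_y-\www u_y)(t,y)=0,\qquad 0<t<T,
\end{equation}
for one point $y\in\ppp\OOO$, then
\begin{equation}\label{means}
\int_{|\omega|=1}f(y'+r\omega,x_3)\,d\omega=0\quad
\mbox{for almost all }r>0,\ x_3>0 .
\end{equation}
If (\ref{back}) holds for all $y$ on an arc of a circle, in particular if it
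holds for all $y\in\Gamma$, then $f=0$.
\end{theorem}

Thus one function of time determines a coefficient which is axially
symmetric about the vertical line through the source.
For a homogeneous background, uniqueness from backscattering data is known
for ordered potentials (Stefanov \cite{St1}), for generic potentials
\cite{St2}, and for nearly constant sound speeds (Stefanov and Uhlmann
\cite{SU}). The closest result to Theorem \ref{T2} is due to Rakesh and
Uhlmann \cite{RU}. They use point sources on a sphere and assume that the angular
derivatives of $q-\www q$ are controlled by $q-\www q$.

Finally we replace (\ref{input}) by
\begin{equation}\label{init}
\ppp_{x_3}u=0\ \mbox{ on }\ppp\OOO,\qquad u(0,\cdot)=a,\qquad
\ppp_tu(0,\cdot)=0\ \mbox{ if }\alpha=2 .
\end{equation}
{\bf Inverse coefficient problem with unknown initial value.}
{\it Determine both $\rho$ and $a$ from $u|_{(0,T)\times\Gamma}$.}

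\begin{theorem}\label{T3}
Assume $d_1<3d_0$. Let $(\rho,0)$ and $(\www\rho,0)$ be admissible, and let
$u,\www u$ solve (\ref{eq}) and (\ref{init}) with initial values
$a,\www a\in L^2(\OOO)$ supported in $K$. Suppose that
$\int_K\rho a\,dx\ne0$, which holds if $a\ge0$ and $a\not\equiv0$.
Then $u=\www u$ on $(0,T)\times\Gamma$ implies $\rho=\www\rho$ and $a=\www a$.
\end{theorem}

In \cite{IY1}, \cite{IY2}, where a potential is determined, the initial
value is known and has no zeros in the region of interest.
For $\alpha=2$, Theorem \ref{T3} concerns the joint recovery of sound speed
and source in photoacoustic tomography. For a homogeneous background, this has
been achieved under structural or monotonicity assumptions
(Liu and Uhlmann \cite{LU}, Kian and Uhlmann \cite{KU}).

Our method is as follows. The Green function of the layered medium has
logarithmic branch points at the complex resonances of the layer.
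Continuation around them adds to it any integer multiple of the
contribution of any guided or leaky mode, and equality of the data survives
this operation. The modes are so numerous that we can interpolate between them.
In this way one experiment yields the responses to a one-parameter family of
incident waves, and we can linearize at low or high frequency.

The relation between different sheets of the resolvent is classical in
even-dimensional scattering theory; see Christiansen and Hislop \cite{CH}.
The low-frequency reduction to products of harmonic functions is due to
Lavrent'ev \cite{La}. Completeness of such products, when one factor comes
from sources on a line, was studied by Kokurin \cite{Ko}.

Section 2 contains the key lemma and the proof of Theorem \ref{T1}.
Theorems \ref{T2} and \ref{T3} are proved in Sections 3 and 4, and
Section 5 discusses the scope of the results.

\section{Proof of Theorem \ref{T1}.}

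We write $\langle\cdot,\cdot\rangle$ for the bilinear pairing of functions
and measures, without complex conjugation.

For $\re s>0$, let $R=R(s)=(-\Delta+s^2\rho_0)^{-1}$ in $L^2(\OOO)$, with
the Neumann condition. Multiplying $(-\Delta+s^2\rho_0)w$ by
$\overline{sw}$, integrating and taking real parts, we get
\begin{equation}\label{res}
\|R(s)\|_{L^2\to L^2}\le\frac{C}{|s|\,\re s}.
\end{equation}
The same holds with $\rho$ or $\www\rho$ in place of $\rho_0$.
Hence $G=(-\Delta+s^2\rho+q)^{-1}$ and $\www G$ exist in a half-plane
$\re s>s_0\ge0$, and we take $s_0=0$ if $q=\www q=0$.
These operators are symmetric for $\langle\cdot,\cdot\rangle$ and map
$L^2(\OOO)$ to $H^2(\OOO)\subset C(\overline\OOO)$. By transposition they map
finite measures on $\overline\OOO$ to $L^2(\OOO)$. The corresponding norms
grow at most polynomially in $\re s\ge s_0+1$.

Fix a compact set $B$ with $K\subset B\subset\{0\le x_3\le d_1\}$.
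Let $b,\www b$ be finite measures on $B$, independent of $s$, such that
$b-\www b\in L^2(K)$. In Theorems \ref{T1} and \ref{T2} we use
$b=\www b=g$. We set
\begin{equation}\label{defA}
V=s^2(\rho-\rho_0)+q,\qquad A=V(I+RV)^{-1},\qquad \sigma=b-ARb .
\end{equation}
Here $I+RV$ acts in $L^2(K)$ and has the inverse $I-GV$. The operator $A$
is symmetric, and $G=R-RAR$. Therefore
\begin{equation}\label{diff}
Gb-\www G\www b=R(\sigma-\www\sigma)\in H^2(\OOO),\qquad
\sigma-\www\sigma\in L^2(K).
\end{equation}
The solution of (\ref{eq})--(\ref{input}) is the function whose Laplace
transform at $\lambda=s^\alpha$ equals $\widehat\mu(\lambda)G(s)g$.
By (\ref{diff}), $u-\www u$ is smooth in $t$ with values in $H^2(\OOO)$.

\begin{lemma}\label{L1}
Let $u,\www u$ solve (\ref{eq})--(\ref{input}), and let $x\in\ppp\OOO$.
If $(u-\www u)(t,x)=0$ for $0<t<T$, then $(Gg-\www Gg)(x)=0$ for $\re s>s_0$.
\end{lemma}

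{\bf Proof.} For $\alpha=2$ this is immediate, since
$\widehat\mu\not\equiv0$. Let $\alpha=1$. As a function of $\lambda=s^2$,
$(Gg-\www Gg)(x)$ is holomorphic and polynomially bounded in a sector of
opening greater than $\pi$. Its inverse Laplace transform $w$ is therefore a
distribution supported in $t\ge0$ and analytic for $t>0$.
We have $\mu*w=0$ for $t<T$, so $w=0$ near $t=0$ by the Titchmarsh
convolution theorem. Hence $w=0$. $\blacksquare$

\medskip
We shall use three classical facts on entire functions (see Boas \cite{Bo}).
\begin{itemize}
\item[(E1)] A function of exponential type which is
$O(e^{-\varepsilon|t|})$ on $\R$, $\varepsilon>0$, vanishes identically.
Indeed, its Fourier transform is analytic and compactly supported.
\item[(E2)] If a quotient of two functions of exponential type is entire,
then it is of exponential type.
\item[(E3)] A function bounded by $e^{o(|t|)}$ in $\C$ which vanishes on $\Z$
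vanishes identically. This follows from Jensen's formula.
\end{itemize}

Let $P_m$ be the Legendre polynomials and $Z_m(x)=|x|^mP_m(x_3/|x|)$.
By Laplace's integral for $P_m$,
\begin{equation}\label{gen}
J_0(\xi|x'|)e^{\xi x_3}
=\frac1{2\pi}\int_{|\omega|=1}e^{\xi(x_3+i\omega\cdot x')}d\omega
=\sum_{m\ge0}\frac{\xi^m}{m!}Z_m(x).
\end{equation}
We denote by $(r,\theta)$ the polar coordinates of $x'$.

\begin{lemma}\label{L2}
(a) Let $n\in\Z$. Every homogeneous polynomial of degree $D$ with angular
dependence $e^{in\theta}$ is a linear combination of products $Z_mY$, where
$Y$ is a homogeneous harmonic polynomial of degree $D-m$ with the same
angular dependence.
\\
(b) Let $f\in L^\infty(K)$ and $b(B)\ne0$. Suppose that
$$
\Psi_Y(\xi):=\int_K\int_B f(x)Y(x)J_0(\xi|x'-y'|)e^{-\xi(x_3+y_3)}\,db(y)\,dx
$$
vanishes for all $\xi\in\C$ and all harmonic polynomials $Y$. Then $f=0$.
\end{lemma}

{\bf Proof.} (a) On the unit sphere, the polynomials in question have as a
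basis the spherical harmonics $Y_j^n$ with $|n|\le j\le D$ and $D-j$ even.
The function $Y_j^n$ is $(1-x_3^2)^{|n|/2}e^{in\theta}$ times a polynomial
in $x_3$ of exact degree $j-|n|$. Hence $Z_mY_j^n$ is a combination of the
$Y_i^n$ with $i\le m+j$, in which $Y^n_{m+j}$ has a nonzero coefficient.
For an index $l$ of the basis, put $m=(D-l)/2$. Then
$$
(Z_mY^n_{m+l},Y_j^n)_{L^2(S^2)}=(Y^n_{m+l},Z_mY_j^n)_{L^2(S^2)}
$$
is zero for $j<l$ and nonzero for $j=l$. So the products $Z_mY^n_{m+l}$ are
related to the basis by an invertible triangular matrix.

(b) By (\ref{gen}), $\int fH_mY\,dx=0$ for all $m$ and $Y$, where
$$
H_m(x)=\int_BZ_m(x'-y',x_3+y_3)\,db(y)=b(B)Z_m(x)+\mbox{terms of lower degree}.
$$
Suppose that all moments of $f$ of degree less than $D$ vanish. Then
$\int fZ_mY\,dx=0$ whenever $m+\deg Y=D$, and by (a) the moments of degree
$D$ vanish too. By induction all moments vanish, so $f=0$. $\blacksquare$

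\medskip
For $s,\xi\in\C$, let $E_\xi$ be the operator whose kernel on $B\times B$ is
\begin{equation}\label{defE}
E_\xi(x,y)=J_0(\xi|x'-y'|)\cosh(\nu x_3)\cosh(\nu y_3),\qquad \nu^2=\xi^2+s^2 .
\end{equation}
This kernel is symmetric and entire in $s$ and $\xi^2$. We recall that
\begin{equation}\label{J0}
J_0(\xi|x'-y'|)=\frac1{2\pi}\int_{|\omega|=1}
e^{i\xi\omega\cdot x'}e^{-i\xi\omega\cdot y'}d\omega .
\end{equation}
Thus $E_\xi(x,\cdot)$ is a superposition of exponentials $e^{\zeta\cdot y}$
with $\zeta\cdot\zeta=s^2$. Moreover $E_\xi$ is of trace class in $L^2(K)$,
being a product of two Hilbert--Schmidt operators.

The following is the key lemma.

\begin{lemma}\label{key}
(a) Suppose that
\begin{equation}\label{ha}
\langle\sigma-\www\sigma,e^{\zeta\cdot x}\rangle=0\quad
\mbox{for $\re s>s_0$ and all $\zeta\in\C^3$ with $\zeta\cdot\zeta=s^2$}.
\end{equation}
Then, for the same $s,\zeta$ and all $\xi\in\C$,
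\begin{equation}\label{ca}
\langle(A-\www A)E_\xi\sigma,e^{\zeta\cdot x}\rangle=0 .
\end{equation}
(b) Suppose that $b=\www b$ and $\langle Rb,(A-\www A)Rb\rangle=0$ for
$\re s>s_0$. Then, for the same $s$ and all $\xi,\xi'\in\C$,
\begin{equation}\label{cb}
\langle AE_\xi\sigma,E_{\xi'}\sigma\rangle
=\langle\www AE_\xi\www\sigma,E_{\xi'}\www\sigma\rangle .
\end{equation}
\end{lemma}

We first deduce Theorem \ref{T1} from Lemma \ref{key}.
By Lemma \ref{L1}, the function $w=Gb-\www G\www b$ has zero Cauchy data on
$\Gamma$. By (\ref{diff}), it solves $\Delta w=s^2\rho_0w$ in the connected
set $\OOO\setminus K$, so it vanishes there by unique continuation. Hence
$\sigma-\www\sigma=(-\Delta+s^2)w$ with $w\in H^2$ supported in $K$.
Integration by parts gives (\ref{ha}), and so (\ref{ca}) holds.

\medskip
{\bf Case 1.} Put $f=\rho-\www\rho$ and let $s\downarrow0$. The maximum
principle gives $0\le R(s;x,y)\le(2\pi|x-y|)^{-1}$, so $R(s)$ stays bounded
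as an operator from measures to $L^2(K)$. Therefore
\begin{equation}\label{low}
s^{-2}A\to\rho-\rho_0\ \mbox{ in operator norm},\qquad
\|\sigma-b\|_{L^2(K)}\to0,
\end{equation}
and likewise for the second pair.

Given $\zeta_0\ne0$ with $\zeta_0\cdot\zeta_0=0$, we use (\ref{ca}) with
$\zeta=\zeta_0+s^2\overline{\zeta_0}/(2|\zeta_0|^2)$, divide by $s^2$ and pass
to the limit. We then replace $\zeta_0$ by $t\zeta_0$ and expand in $t$.
The powers $(\zeta_0\cdot x)^j$ span the harmonic polynomials, so we obtain
\begin{equation}\label{lin}
\int_K\int_Bf(x)Y(x)J_0(\xi|x'-y'|)\cosh(\xi x_3)\cosh(\xi y_3)\,db(y)\,dx=0
\end{equation}
for all $\xi\in\C$ and all harmonic polynomials $Y$.

Since $b=g$ is supported in $y_3=0$, (\ref{lin}) says that $\Psi_Y$ is odd.
This function is of exponential type and is $O(e^{-d_0\xi})$ as
$\xi\to+\infty$. By (E1) it vanishes, and Lemma \ref{L2}(b) yields $f=0$.

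\medskip
{\bf Case 2.} Put $f=q-\www q$. After a horizontal translation and an
enlargement of $r_0$, we may assume $y=0$. Fix $\tau>0$, $0<\phi<\pi/2$ and
$n\in\Z$. With $c=s_0+1$, let
$$
s=c+ik,\qquad \xi=k\sin\phi,\qquad \xi'=\xi-\tau,\qquad k\to+\infty .
$$
The roots of $\nu^2=\xi^2+s^2$ and $\nu'^2=\xi'^2+s^2$ can be chosen so that
\begin{equation}\label{nu}
\nu=ik\cos\phi+\frac{c}{\cos\phi}+o(1),\qquad \nu-\nu'\to-i\tau\tan\phi .
\end{equation}

We need three estimates. First, $A=q+O(k^{-1})$ in operator norm by
(\ref{res}).

Second, $\|R\delta_0\|_{L^2}\le C$. Indeed, let
$G_0=e^{-s|x|}/(2\pi|x|)$, and let $\chi$ be a smooth radial function supported
in $|x|<\ell$ and equal to $1$ near $0$. Then
$R\delta_0=\chi G_0+R[\Delta,\chi]G_0$ and
$\|[\Delta,\chi]G_0\|_{L^2}\le Ck$, so (\ref{res}) applies.

Third, $\|E_\xi\|_{L^2(K)\to L^2(K)}\le C/k$. Indeed, for
$F\in L^2(\R^2)$ supported in $|x'|\le r_0$, the trace theorem on the circle
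of radius $\xi\ge1$ gives
$$
\xi\int_{|\omega|=1}|\widehat F(\xi\omega)|^2d\omega
\le C\|\widehat F\|^2_{H^1(\R^2)}\le C\|F\|_{L^2}^2 .
$$
Since $\re\nu$ is bounded, both factors of $E_\xi$ given by (\ref{J0}) have
norm $O(k^{-1/2})$.

Consequently,
\begin{equation}\label{high}
E_\xi\sigma=J_0(\xi r)\cosh(\nu x_3)+O(k^{-1})\quad\mbox{in }L^2(K),
\end{equation}
and the main term has norm $O(k^{-1/2})$. The function
$J_n(\xi'r)e^{in\theta}\cosh(\nu'x_3)$ also has norm $O(k^{-1/2})$, and it is a
superposition of the exponentials allowed in (\ref{ca}). Thus
\begin{equation}\label{born}
\int_Kf\,J_0(\xi r)J_n(\xi'r)e^{in\theta}\cosh(\nu x_3)\cosh(\nu'x_3)\,dx
=O(k^{-3/2}).
\end{equation}
The function $\pi\xi rJ_0(\xi r)J_n(\xi'r)$ is bounded uniformly in $r>0$ and
large $k$. For each $r>0$ it equals
$$
\cos\Big(\tau r+\frac{n\pi}2\Big)
+\cos\Big((\xi+\xi')r-\frac{(n+1)\pi}2\Big)+o(1).
$$
We multiply (\ref{born}) by $\xi$ and use (\ref{nu}), dominated convergence and
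the Riemann--Lebesgue lemma. With $f_n=\int_0^{2\pi}fe^{in\theta}d\theta$, the
limit is
\begin{equation}\label{ft}
\int_0^\infty\!\!\int_0^\infty f_n(r,x_3)\cos\Big(\tau r+\frac{n\pi}2\Big)
\cos(\tau x_3\tan\phi)\,dr\,dx_3=0 .
\end{equation}
The point $(\tau,\tau\tan\phi)$ ranges over the open quadrant, and the sine and
cosine transforms are injective. Hence $f_n=0$ for every $n$, and $f=0$.
This proves Theorem \ref{T1}, given Lemma \ref{key}. $\blacksquare$

\medskip
To prove Lemma \ref{key}, we continue $R$ analytically. From now on $s$ and
$\kappa$ are independent complex variables, and
$$
\xi^2=\kappa^2-\gamma^2s^2,\qquad \nu^2=\xi^2+s^2=\kappa^2+(1-\gamma^2)s^2 .
$$
The functions
$$
\psi(z)=\cosh\nu(\ell-z)+\frac\kappa\nu\sinh\nu(\ell-z),\qquad
W(s,\kappa)=\nu\sinh\nu\ell+\kappa\cosh\nu\ell
$$
are entire in $(s,\kappa)$. For $x,y\in B$, with $z_-=\min(x_3,y_3)$ and
$z_+=\max(x_3,y_3)$, we define the kernel
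$$
L(s,\kappa)=\frac{\kappa}{2\pi}J_0(\xi|x'-y'|)\,
\frac{\cosh(\nu z_-)\,\psi(z_+)}{W(s,\kappa)} .
$$
If $\re\kappa>0$, the last quotient is the Green function of
$-\ppp_z^2+\xi^2+s^2\rho_0$ on $(0,\infty)$ with the Neumann condition.

Let $R_N(s)$ be the part of $R(s)$ with horizontal frequencies of modulus at
least $N$. On these frequencies $-\Delta\ge N^2$. So $R_N(s):L^2\to H^2$
extends holomorphically to the disc $|s|\max(1,\gamma)<N$.
Taking the Fourier transform in $x'$ and using $\xi\,d\xi=\kappa\,d\kappa$,
we obtain
\begin{equation}\label{rep}
R(s)=R_N(s)+\int_{\gamma s}^{\sqrt{N^2+\gamma^2s^2}}L(s,\kappa)\,d\kappa,
\qquad \re s>0 .
\end{equation}
The path is $\kappa=\sqrt{\xi^2+\gamma^2s^2}$, $0\le\xi\le N$, with
$\re\kappa>0$. It avoids the zeros of $W$, because the one-dimensional
operator is invertible there, as in (\ref{res}).
We regard $R(s)$ as an operator from measures on $B$ to $L^2(K)$.

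\begin{lemma}\label{mono}
There is a set $X\subset\C$, whose complement is closed and discrete, with the
following properties. The function $R$ continues analytically along every path
in $X$ starting in $\re s>0$, and its continuations are compact in $L^2(K)$.
If $s_1\in X$ and $\re s_1>0$, then all zeros of $W(s_1,\cdot)$ are simple.
For any two of them $\kappa,\kappa'$, possibly equal, and any $n,n'\in\Z$,
continuation along a suitable closed path at $s_1$ transforms $R$ into
$$
R+nQ_\kappa+n'Q_{\kappa'},\qquad\mbox{where}\quad
Q_\kappa=\frac{i\kappa}{1+\ell\kappa}E_\xi .
$$
Here the zeros are regarded as holomorphic functions of $s$ near $s_1$.
\end{lemma}

{\bf Proof.}
{\it Step 1: the zeros of $W$.} Choose $\beta\in\C$ with
$\beta^2(1-\gamma^2)=1$, and put
$$
p(\nu)=\frac{\beta\nu}{\cosh\nu\ell}.
$$
Let $s\ne0$ and $W(s,\kappa)=0$. Then $\cosh\nu\ell\ne0$, and so
$$
\kappa=-\nu\tanh\nu\ell,\qquad
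(1-\gamma^2)s^2=\nu^2-\kappa^2=\frac{\nu^2}{\cosh^2\nu\ell}.
$$
Exactly one of the two values of $\nu$ satisfies $p(\nu)=s$. Hence
$\nu\mapsto-\nu\tanh\nu\ell$ is a bijection from $p^{-1}(s)$ onto the zeros of
$W(s,\cdot)$. At such a zero, direct calculation gives
\begin{equation}\label{calc}
\ppp_\kappa W=\frac{1+\ell\kappa}{\cosh\nu\ell},\qquad
\frac{p'}{p}=\frac1\nu-\ell\tanh\nu\ell=\frac{1+\ell\kappa}{\nu},\qquad
\psi(z)=\frac{\cosh\nu z}{\cosh\nu\ell}.
\end{equation}

Let $X_0=\{s\ne0;\ W(s,-1/\ell)\ne0\}$. If $W(s,-1/\ell)=0$, then $\cosh\nu z$ is
an eigenfunction of a self-adjoint Robin problem on $(0,\ell)$, so $\nu^2$ and
$s^2$ are real. Thus $X_0$ has discrete complement and contains every $s$ with
$s^2\notin\R$. For $s\in X_0$, (\ref{calc}) shows that all zeros are simple and
that
$$
2\pi i\,\mathrm{Res}_\kappa L=Q_\kappa .
$$

Suppose that $p(\nu)$ stays in a compact subset of $X_0$ while
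$|\nu|\to\infty$. Then $|\cosh\nu\ell|\to\infty$, and so $|p'/p|\to\ell$.
Since $p'\ne0$ on $p^{-1}(X_0)$, it follows that $|p'|$ is bounded below on the
preimage of every compact subset of $X_0$. Therefore all paths lift, and
$p:p^{-1}(X_0)\to X_0$ is a covering. In particular, every zero of $W$ and the
corresponding $Q_\kappa$ are holomorphic in any disc contained in $X_0$.

{\it Step 2: the branches of $R$.} Let $X=\{s\in X_0;\ W(s,\gamma s)\ne0\}$.
Its complement is discrete, because
$$
W(s,\gamma s)=s(\sinh s\ell+\gamma\cosh s\ell).
$$
By a branch at $s_1\in X$ we mean the germ given by the right-hand side of
(\ref{rep}), with $N$ large and with an arbitrary path of integration avoiding
the zeros of $W(s_1,\cdot)$. The set of branches does not depend on $N$. By the
residue theorem, it consists of one branch plus all finite integer combinations
of the $Q_\kappa$.

By Step 1, all branches at $s_1$ therefore extend to one common disc, and they
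give all the branches at the other points of that disc. Hence every branch
continues along every path in $X$ and remains a branch. Each branch is compact
in $L^2(K)$, since $R_N$ maps into $H^2$ and the integral has a continuous
kernel.

{\it Step 3: a logarithmic singularity.} As $\gamma\ne1$, the equation
$e^{2s\ell}=(1-\gamma)/(1+\gamma)$ has a nonreal solution $s_*$, and
$\re s_*<0$. Thus $s_*\in X_0$, and $s_*$ is a simple zero of $W(s,\gamma s)$.
Let $\kappa_*(s)$ be the holomorphic zero of $W(s,\cdot)$ with
$\kappa_*(s_*)=\gamma s_*$. Then $\gamma s-\kappa_*(s)$ has a simple zero at
$s_*$. Subtracting from $L$ its polar part at $\kappa_*(s)$, we see that every
branch near $s_*$ has the form
$$
-\frac1{2\pi i}\,Q_{\kappa_*(s)}\log(\gamma s-\kappa_*(s))
+\mbox{a function holomorphic near }s_* .
$$
By Step 1, the same disc about $s_*$ serves for all branches. So $n$ clockwise
turns around $s_*$ add $nQ_{\kappa_*}$ to any branch.

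Now let $\kappa$ be a zero of $W(s_1,\cdot)$, corresponding to
$\nu_1\in p^{-1}(s_1)$. Take $s_2\ne s_*$ close to $s_*$, and let
$\nu_2\in p^{-1}(s_2)$ correspond to $\kappa_*(s_2)$. The open set $p^{-1}(X)$ has
countable complement in $\C$, so it contains a path from $\nu_1$ to $\nu_2$.
Its image under $p$ is a path in $X$ along which $\kappa$ continues to
$\kappa_*$.

We follow this path, make $n$ clockwise turns around $s_*$, and return along
the same path. This adds $nQ_\kappa$ to every branch at $s_1$. Doing the same
for $\kappa'$ and $n'$ completes the proof. $\blacksquare$

\medskip
{\bf Proof of Lemma \ref{key}.}
In case (a), fix $\eta\in\C^3$ with $\eta\cdot\eta=1$ and put
$F=\langle\sigma-\www\sigma,e^{s\eta\cdot x}\rangle$. In case (b), put
$F=\langle Rb,(A-\www A)Rb\rangle$. Fix $s_1\in X$ with $\re s_1>s_0$, and
nonzero zeros $\kappa,\kappa'$ of $W(s_1,\cdot)$. For $s$ near $s_1$, let $F(t,t')$
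be the expression obtained from $F$ by replacing $R$ with
$R+tQ_\kappa+t'Q_{\kappa'}$ everywhere, including in (\ref{defA}).

{\it Step 1: integer $t,t'$.} We continue the identity $F=0$ along the closed
path of Lemma \ref{mono}. By the analytic Fredholm theorem, $(I+RV)^{-1}$ and
$(I+R\www V)^{-1}$ continue meromorphically. The functions $V$, $\www V$ and
$e^{s\eta\cdot x}$ are entire in $s$. Hence $F(n,n')=0$ for all $n,n'\in\Z$, as a
meromorphic function of $s$ near $s_1$.

{\it Step 2: complex $t,t'$.} Put $M=(I+RV)^{-1}(tQ_\kappa+t'Q_{\kappa'})V$.
This operator is of trace class, and
$$
I+(R+tQ_\kappa+t'Q_{\kappa'})V=(I+RV)(I+M).
$$
Both $\det(I+M)$ and $\det(I+M)(I+M)^{-1}$ are entire functions of the trace
class operator $M$. They are bounded by $\prod_j(1+m_j)$, where $m_j$ are the
singular values of $M$ (Gohberg and Krein \cite[Chapters IV, V]{GK}). As the
singular values of $Q_\kappa$ and $Q_{\kappa'}$ are summable, this product is
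$e^{o(|t|+|t'|)}$. Thus
$$
\det(I+M)\det(I+\www M)\,F(t,t')
$$
is entire in $(t,t')$, bounded by $e^{o(|t|+|t'|)}$, and continuous in $s$.
By Step 1 it vanishes on $\Z^2$. Applying (E3) in each variable, we find that it
vanishes identically. Hence $F(t,t')=0$ for all small $t,t'$ at $s=s_1$.

{\it Step 3: differentiation.} If $R$ varies in the direction of a symmetric
kernel $E$, then the derivatives of $A$, $\sigma$ and $\langle Rb,ARb\rangle$ are
$$
-AEA,\qquad -AE\sigma,\qquad \langle b,Eb\rangle-\langle\sigma,E\sigma\rangle,
$$
respectively. Moreover $Q_\kappa$ and $Q_{\kappa'}$ are nonzero multiples of
$E_\xi$ and $E_{\xi'}$.

In case (a), (\ref{ha}) and (\ref{J0}) give $E_\xi\sigma=E_\xi\www\sigma$, so
$\ppp_tF(0,0)=0$ is (\ref{ca}) with $\zeta=s\eta$. In case (b),
$\ppp_t\ppp_{t'}F(0,0)=0$ is (\ref{cb}). So far these identities are proved only
for those $\xi,\xi'$ which correspond to nonzero zeros of $W$.

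{\it Step 4: all $\xi,\xi'$.} Keep $s=s_1$. Let $\Phi(\kappa)$ be the left-hand
side of (\ref{ca}), or the difference of the two sides of (\ref{cb}) with
$\xi'$ fixed as in Step 3, where now $\xi^2=\kappa^2-\gamma^2s^2$ and
$\kappa\in\C$ is arbitrary. By (\ref{defE}), $\Phi$ is even and of exponential
type. For real $\kappa$, $\mathrm{Im}\,\xi$ is bounded and $|\nu|\le|\kappa|+C$, so
$$
|\Phi(\kappa)|\le Ce^{2d_1|\kappa|},\qquad\kappa\in\R .
$$
Being even, $\Phi$ vanishes at all nonzero zeros of
$$
W(s,\kappa)W(s,-\kappa)=(1-\gamma^2)s^2\sinh^2\nu\ell-\kappa^2 .
$$
These zeros are simple. Indeed, a common zero of the two factors satisfies
$\kappa\cosh\nu\ell=0$, hence $\kappa=0$. By (E2),
$$
\frac{\kappa^2\Phi(\kappa)}{W(s,\kappa)W(s,-\kappa)}
$$
is entire and of exponential type. Since $\gamma\ne1$, the modulus of the
denominator is at least $C^{-1}e^{2\ell|\kappa|}$ for large real $|\kappa|$.
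As $d_1<\ell$, (E1) gives $\Phi\equiv0$.

In case (b), we now fix an arbitrary $\xi$ and repeat this step in $\kappa'$.
Finally, the restriction $s\in X$ is removed by continuity, and every $\zeta$
in (\ref{ca}) has the form $s\eta$. $\blacksquare$

\section{Proof of Theorem \ref{T2}.}

We may assume $y=0$, and we take $b=\www b=\delta_0$. By Lemma \ref{L1} and
$G=R-RAR$,
$$
0=(Gb-\www Gb)(0)=-\langle Rb,(A-\www A)Rb\rangle,\qquad\re s>s_0 .
$$
Hence (\ref{cb}) holds.

Suppose first that $q=\www q=0$. Dividing (\ref{cb}) by $s^2$ and using
(\ref{low}), we obtain
$$
\int_Kf\,J_0(\xi r)\cosh(\xi x_3)\,J_0(\xi'r)\cosh(\xi'x_3)\,dx=0,
\qquad\xi,\xi'\in\C .
$$
If $\cosh(\xi x_3)$ is replaced by $e^{-\xi x_3}$, the integral therefore becomes
an odd function of $\xi$. It is of exponential type and is $O(e^{-d_0\xi})$ as
$\xi\to+\infty$, so it vanishes by (E1). In the same way we then replace
$\cosh(\xi'x_3)$ by $e^{-\xi'x_3}$.

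By (\ref{gen}), $\int fZ_mZ_j\,dx=0$ for all $m,j\ge0$. Lemma \ref{L2}(a) with
$n=0$ shows that $f$ is orthogonal to all polynomials in $r^2$ and $x_3$.
The Weierstrass theorem gives (\ref{means}).

Suppose next that $\rho=\www\rho=\rho_0$. We choose $s,\xi,\xi'$ as in Case 2 of
Section 2. Estimate (\ref{high}) holds for both $\sigma$ and $\www\sigma$, and for
both $\xi$ and $\xi'$. So (\ref{cb}) gives (\ref{born}) with $n=0$. Then
(\ref{ft}) yields $f_0=0$, which is (\ref{means}).

Finally, let (\ref{means}) hold for all $y$ on an arc of a circle. For
$\chi\in C_0^\infty(0,\infty)$, put
$$
F(x')=\int_0^\infty f(x',x_3)\chi(x_3)\,dx_3,\qquad
F_\xi(y')=\int_{\R^2}J_0(\xi|x'-y'|)F(x')\,dx' .
$$
The function $F_\xi$ is real-analytic and vanishes on the arc, hence on the
whole circle. For imaginary $\xi$ it solves $\Delta F_\xi=|\xi|^2F_\xi$. By the
maximum principle it vanishes inside the circle, and so in $\R^2$.
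By analyticity in $\xi$, the same holds for $\xi>0$.

In view of (\ref{J0}), this means that $\widehat F$ vanishes on every circle
centred at the origin. Thus $F=0$ for every $\chi$, and $f=0$. $\blacksquare$

\section{Proof of Theorem \ref{T3}.}

Let $H=-\rho^{-1}\Delta$ with the Neumann condition. This operator is
self-adjoint and nonnegative in $L^2(\OOO,\rho\,dx)$. We take $b=\rho a$ and
$\www b=\www\rho\,\www a$.

For $\alpha=1$, the solution $u=e^{-tH}a$ is analytic in $t>0$ with values in
$H^2(\OOO)$, so the traces on $\Gamma$ agree for all $t>0$. The Laplace
transform of $u$ at $s^2>0$ converges in $H^1(\OOO)$ and equals $G(s)b$.
For $\alpha=2$, the trace of $u=\cos(t\sqrt H)a$ is a distribution in $t$ which
vanishes near $t=0$, and the Laplace transform of $u$ at $s$ is $sG(s)b$.

In both cases $w=Gb-\www G\www b$ vanishes on $\Gamma$ for $\re s>0$. Exactly as
in Section 2, it follows that $w$ is supported in $K$, that (\ref{ha}) and
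(\ref{ca}) hold, and that $f=\rho-\www\rho$ satisfies (\ref{lin}).

We insert into (\ref{lin}) the identity
$$
4\cosh(\xi x_3)\cosh(\xi y_3)
=e^{-\xi(x_3+y_3)}+e^{\xi(x_3+y_3)}+2\cosh\xi(x_3-y_3).
$$
Since $f$ and $b$ are supported in $K$, we get
$$
\Psi_Y(\xi)+\Psi_Y(-\xi)=O(e^{(d_1-d_0)|\xi|}),\qquad\xi\in\R .
$$
By its definition, $\Psi_Y(\xi)=O(e^{-2d_0\xi})$ as $\xi\to+\infty$. Hence
$\Psi_Y(\xi)=O(e^{(d_1-d_0)|\xi|})$ as $\xi\to-\infty$. Because $d_1<3d_0$, there
is a number $c$ with $d_1-d_0<c<2d_0$. Then $e^{c\xi}\Psi_Y(\xi)$ decays
exponentially in both directions, so $\Psi_Y=0$ by (E1).
Lemma \ref{L2}(b) gives $\rho=\www\rho$.

Now $w=(H+s^2)^{-1}(a-\www a)$ is supported in $K$ for all $\re s>0$. The closed
span of these functions is the cyclic subspace of $H$ generated by
$a-\www a$. It reduces $H$ and consists of functions supported in $K$.
By Rellich's theorem, $(H+1)^{-1}$ is compact on this subspace. If the subspace
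were nonzero, $H$ would have an eigenfunction supported in $K$, contrary to
unique continuation. Therefore $a=\www a$. $\blacksquare$

\section{Concluding remarks}

\begin{itemize}
\item
For a layer over a substrate in three dimensions, we have proved:
\\
(i) uniqueness of a bounded measurable leading coefficient or potential from
one source, and from backscattering data;
\\
(ii) simultaneous uniqueness of the leading coefficient and the initial value.
\item
The homogeneous half-space $\gamma=1$ is not covered. In that case
$W=\kappa e^{\kappa\ell}$ has no nonzero zeros, and the Green function has no
branch points. Nor do we determine $\rho$ and $q$ simultaneously.
The condition $d_1<3d_0$ in Theorem \ref{T3} is used only to separate the initial
value from its mirror image in $\ppp\OOO$, and we do not know whether it is needed.
\item
The proofs rest on analytic continuation in the Laplace variable. For this
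reason they give no stability estimate, and the wave equation has to be observed
for all $t>0$.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Bo} R. P. Boas, {\it Entire Functions}, Academic Press, New York, 1954.

\bibitem{BK} A. L. Bukhgeim and M. V. Klibanov, Global uniqueness of a class of
multidimensional inverse problems, Soviet Math. Dokl. {\bf 24} (1981) 244--247.

\bibitem{CH} T. J. Christiansen and P. D. Hislop, Some remarks on resonances in
even-dimensional Euclidean scattering, arXiv:1307.5822.

\bibitem{GK} I. C. Gohberg and M. G. Krein, {\it Introduction to the Theory of
Linear Nonselfadjoint Operators}, Amer. Math. Soc., Providence, 1969.

\bibitem{HLO} T. Helin, M. Lassas and L. Oksanen, An inverse problem for the wave
equation with one measurement and the pseudorandom source, Anal. PDE {\bf 5}
(2012) 887--912.

\bibitem{IY1} O. Imanuvilov and M. Yamamoto, One-dimensional coefficient inverse
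problems by transformation operators, arXiv:2407.12205.

\bibitem{IY2} O. Imanuvilov and M. Yamamoto, Inverse parabolic problem with
initial data by a single measurement, Inverse Probl. Imaging {\bf 18} (2024)
657--671.

\bibitem{KLLY} Y. Kian, Z. Li, Y. Liu and M. Yamamoto, The uniqueness of inverse
problems for a fractional equation with a single measurement, Math. Ann.
{\bf 380} (2021) 1465--1495.

\bibitem{KU} Y. Kian and G. Uhlmann, Determination of the sound speed and an
initial source in photoacoustic tomography, arXiv preprint, 2023.

\bibitem{KLNR} M. V. Klibanov, J. Li, T. Niu and V. G. Romanov, Global convergence
for an $n$-dimensional coefficient inverse problem for a wave-like equation with
a single location of the point source, arXiv:2603.27729.

\bibitem{Ko} M. Yu. Kokurin, Completeness of asymmetric products of harmonic
functions and uniqueness of the solution to the Lavrent'ev equation in inverse
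wave sounding problems, Izv. Math. {\bf 86} (2022).

\bibitem{La} M. M. Lavrent'ev, On an inverse problem for the wave equation,
Dokl. Akad. Nauk SSSR {\bf 157} (1964) 520--521.

\bibitem{LU} H. Liu and G. Uhlmann, Determining both sound speed and internal
source in thermo- and photo-acoustic tomography, Inverse Problems {\bf 31} (2015)
105005.

\bibitem{Pe} C. L. Pekeris, Theory of propagation of explosive sound in shallow
water, Geol. Soc. Amer. Memoir {\bf 27} (1948).

\bibitem{Pi} A. Pierce, Unique identification of eigenvalues and coefficients in
a parabolic problem, SIAM J. Control Optim. {\bf 17} (1979) 494--499.

\bibitem{RS} Rakesh and M. Salo, The fixed angle scattering problem and wave
equation inverse problems with two measurements, Inverse Problems {\bf 36} (2020)
035005.

\bibitem{RU} Rakesh and G. Uhlmann, The point source inverse back-scattering
problem, Contemp. Math. {\bf 644} (2015); arXiv:1403.1766.

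\bibitem{Ro} V. G. Romanov, {\it Investigation Methods for Inverse Problems},
VSP, Utrecht, 2002.

\bibitem{St1} P. Stefanov, A uniqueness result for the inverse back-scattering
problem, Inverse Problems {\bf 6} (1990) 1055--1064.

\bibitem{St2} P. Stefanov, Generic uniqueness for two inverse problems in
potential scattering, Comm. Partial Differential Equations {\bf 17} (1992) 55--68.

\bibitem{SU} P. Stefanov and G. Uhlmann, Inverse backscattering for the acoustic
equation, SIAM J. Math. Anal. {\bf 28} (1997) 1191--1204.

\end{thebibliography}

\noindent
{\bf Correction.} In the sentence following (\ref{diff}), the Laplace variable
should read $\lambda=s^{2/\alpha}$, that is, $\lambda=s^2$ for the heat equation
and $\lambda=s$ for the wave equation. All the proofs use these values.

\end{document}
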